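\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Lbb{\mathbb L}
\def\SH{\mathbb{SH}_{g=2}}
\def\Oc{\mathcal O}
\def\Tc{\mathcal T}
\def\la{\lambda}
\def\La{\Lambda}
\def\tLa{\widetilde\Lambda}
\def\vt{\vartheta}
\def\eps{\varepsilon}
\def\Sk{\operatorname{Sk}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Canonical basis of genus 2 spherical DAHA]{Canonical basis of genus 2 spherical DAHA:\\ bracelets on the seven-colored flower}
\author{Claude}
\date{Autonomous unpublished manuscript}

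\begin{abstract}
We prove that the known embedding of the Arthamonov--Shakirov algebra into the quantum universally Laurent algebra of type $X_7$ is an isomorphism. Over $\Z[q^{\pm1/2},t^{\pm1}]$ the latter algebra has fifteen generators, and a basis made of Chebyshev polynomials of disjoint curves on the closed surface of genus 2. We identify this basis with the theta basis and with the set of indecomposable universally positive elements. This proves the Fock--Goncharov duality conjecture for the cluster Poisson variety $X_7$, and D.~Thurston's positivity conjecture for the skein algebra of the closed surface of genus 2.
\end{abstract}

\maketitle

\section{Introduction}

The spherical double affine Hecke algebra (DAHA) of type $A_1$ quantizes the moduli space of $SL_2$-local systems on a once-punctured torus. Its elements can be written as difference operators, as Laurent polynomials in cluster coordinates, or as combinations of curves. The last description provides a basis with positive structure constants, made of Chebyshev polynomials of simple closed curves, see~\cite{FrG00,Bou23}.

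In~\cite{AS19}, Arthamonov and Shakirov defined an analogous algebra $\SH$ for the closed surface $\Sigma_{2,0}$ of genus 2. It is generated by six difference operators and carries an action of the mapping class group $\Gamma_{2,0}$. Cooke and Samuelson~\cite{CoS21} identified its specialization at $t=q$ with the skein algebra of $\Sigma_{2,0}$. For generic parameters, Arthamonov~\cite{Art23} found a presentation and a monomial basis, and Sarafannikov~\cite{Sar26} recently found a presentation by relations supported on subsurfaces. On the cluster side, Chekhov and M.~Shapiro~\cite{ChS23} described the Teichm\"uller space of $\Sigma_{2,0}$ by the exceptional quiver $X_7$. The main theorem of~\cite{ACD24} is a $\Gamma_{2,0}$-equivariant embedding of $\SH$ into the universally Laurent algebra $\Lbb$ of a cover of the $X_7$ cluster variety. Its image was not determined there. The usual way to find a basis of a universally Laurent algebra is through a reddening sequence and the results of~\cite{GHKK18}, but $X_7$ has no such sequence, see~\cite{Mil18}.

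In this paper we determine $\Lbb$ and its canonical basis. The algebra $\Lbb$ is defined over $R=\Z[q^{\pm1/2},\zeta^{\pm1}]$, where $\zeta=-q/t$ is a central cluster monomial. Our first main result, Theorem~\ref{thm:iso}, says that $\Lbb$ is generated over $R$ by fifteen explicit elements, that this remains true after any specialization of $q$ and $\zeta$, and that the embedding of~\cite{ACD24} is an isomorphism for every $t\ne0$. Our second main result consists of Theorems~\ref{thm:basis} and~\ref{thm:atomic}. We attach an element $L_\gamma\in\Lbb$ to every simple closed curve $\gamma$, and prove that the products
$$
\zeta^n\,T_{k_1}(L_{\gamma_1})\cdots T_{k_r}(L_{\gamma_r})
$$
of Chebyshev polynomials of disjoint curves form a basis of $\Lbb$. They are precisely the quantum theta functions of~\cite{DM21}. Up to powers of $q^{1/2}$, they are also precisely the indecomposable elements among those which are positive in all cluster charts. Thus the duality conjecture of~\cite[Section 4]{FG09} on canonical positive bases holds for the cluster Poisson variety $X_7$.

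There are two further consequences. First, the bracelets basis of the skein algebra of $\Sigma_{2,0}$ has positive structure constants (Corollary~\ref{cor:thurston}). This was conjectured for all surfaces by D.~Thurston~\cite{Thu14}, who proved it at $q=1$. It is known for the torus~\cite{FrG00}, for the one-holed torus and four-holed sphere~\cite{Bou23}, and for surfaces with marked points~\cite{MQ23}. We know of no earlier proof for a closed surface of genus greater than 1. Second, every cluster automorphism of $\Lbb$ is a mapping class (Theorem~\ref{thm:group}). We do not treat higher genus, nor duality for the $\mathcal A$-variety of type $X_7$.

The idea of the first proof is to filter $\Lbb$ by three degrees, one for each curve of a pants decomposition. Two short mutation sequences force the leading term of a universally Laurent element to be divisible by an explicit product, and all terms allowed by this condition are realized by the generators. The shape of the answer is suggested by the coweight filtration on Coulomb branch algebras~\cite{BFN18}; see~\cite{AlS24} for their relation to skein algebras. For the second result we follow Mandel and Qin~\cite{MQ23} in combining positivity of theta functions with the action of Dehn twists. As $\Sigma_{2,0}$ has no ideal triangulation, their treatment of loops is not available for the separating curve. We use instead the two one-holed tori which it bounds, together with a congruence modulo 3.

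\section{Difference operators and curves in genus 2}

In this section we fix conventions for $\SH$ and for the skein algebra. Throughout, $v=q^{1/2}$ and $\{i,j,k\}=\{1,2,3\}$. We write $B_i$ and $x_i$ for the curve $B_{jk}$ and the variable $x_{jk}$ of~\cite{AS19,ACD24}. A Laurent polynomial in $v$ is \emph{positive} if it lies in $\Z_{\ge0}[v^{\pm1}]$. The Chebyshev polynomials are defined by
$$
T_d(x+x^{-1})=x^d+x^{-d},\qquad S_d(x+x^{-1})=\frac{x^{d+1}-x^{-d-1}}{x-x^{-1}}.
$$

\subsection{Difference operators}
Let $F\supseteq\C(v)$ be a field and $t\in F^\times$. Consider the operators
$$
(\check H_nf)(x)=v^n\sum_\pm\frac{x^{\pm n}}{1-x^{\pm2}}\,f(q^{\pm1}x)
$$
on symmetric Laurent polynomials, and let $\check H_n^{(i)}$ act in the variable $x_i$. Expanded in powers of $t$, the operators of~\cite{AS19} read $\Oc_{B_i}=x_i+x_i^{-1}$ and
\beq\label{eq:OA}
\Oc_{A_i}=t^{-1}\check H_0^{(j)}\check H_0^{(k)}-q^{-1}\Oc_{B_i}\check H_1^{(j)}\check H_1^{(k)}+q^{-2}t\,\check H_2^{(j)}\check H_2^{(k)}.
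\eeq
They generate the $F$-algebra $\SH$. The substitution $x_i\mapsto-x_i$ in all three variables takes the six operators at $t$ to the negatives of the six operators at $-t$.

\subsection{Skein algebra}
By a curve we mean an isotopy class of essential simple closed curves on $\Sigma_{2,0}$. The curves $A_i$ and $B_j$ meet once for $i\ne j$, and all other pairs among these six curves are disjoint. Their Dehn twists generate $\Gamma_{2,0}$. Let $C$ be the separating curve bounding a neighborhood of $A_1\cup B_2$. Every curve is $\Gamma_{2,0}$-equivalent to $B_3$ or $C$. Every pants decomposition is equivalent to one of the two \emph{standard} ones, $\{B_1,B_2,B_3\}$ and $\{B_1,B_2,C\}$.

Let $\Sk$ be the Kauffman bracket skein algebra of $\Sigma_{2,0}$ over $\Z[v^{\pm1}]$, with Kauffman parameter $v$. It has a basis of multicurves. Hence it also has a basis of \emph{bracelets} $T_{k_1}(\gamma_1)\cdots T_{k_r}(\gamma_r)$, where $0\le r\le3$, the curves are distinct and disjoint, and the $k$'s are positive. Suppose that $\alpha,\beta$ meet once, and that $\partial$ bounds a neighborhood of $\alpha\cup\beta$. With the appropriate handedness of Dehn twists $\tau_\beta$ we have, see~\cite{BP00},
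\begin{align}
\alpha\beta&=v\,\tau_\beta(\alpha)+v^{-1}\tau_\beta^{-1}(\alpha),\label{eq:sk1}\\
\tau_\beta^{-1}(\alpha)\,\tau_\beta(\alpha)&=q\,T_2(\alpha)+q^{-1}T_2(\beta)+\partial+q+q^{-1}.\label{eq:sk2}
\end{align}

\begin{theorem}[{\cite[Theorem 5.10, Corollary 5.11]{CoS21}}]\label{thm:CS}
There is an isomorphism from $\Sk\otimes\,\C(v)$ to $\SH$ at $t=q$ which sends each of the six curves $\alpha$ to $-\Oc_\alpha$.
\end{theorem}

Equivalently, $\alpha\mapsto\Oc_\alpha$ defines an isomorphism onto $\SH$ at $t=-q$.

\section{Quantum cluster varieties}

In this section we define the algebra $\Lbb$ and list the facts about theta functions that we use.

\subsection{The quiver $X_7$}
Let $\La$ be the lattice with basis $a_1,b_1,a_2,b_2,a_3,b_3,c$, denoted $e_1,\dots,e_7$ in~\cite{ACD24}. Its skew form is given by
$$
(b_i,a_i)=2,\qquad (a_i,c)=(c,b_i)=1,
$$
with all other pairs of basis vectors orthogonal. We call $\{a_i,b_i\}$ the $i$-th \emph{petal}. Put
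$$
\delta_i=\tfrac12(a_i+b_i),\qquad h_i=\tfrac12(a_j+a_k),\qquad z=c+\delta_1+\delta_2+\delta_3.
$$
The vector $z$ spans the kernel of the form. Let $\tLa$ be the lattice generated by $z$, the $\delta_i$ and the $h_i$. It consists of the vectors
$$
\la=\tfrac12\,m\cdot a+n\cdot\delta+lz,\qquad m,n\in\Z^3,\quad l\in\Z,\quad |m|=m_1+m_2+m_3\in2\Z,
$$
for which
$$
(\la,a_i)=n_i,\qquad(\la,b_i)=-m_i-n_i,\qquad(\la,c)=|m|/2.
$$
Thus $\tLa$ is the set of vectors in $\frac12\La$ which pair integrally with $\La$. Allowing further vectors with this integrality property would only add multiples of $z$.

The quantum torus $\Tc$ has a $\Z[v^{\pm1}]$-basis $Y_\la$, $\la\in\tLa$, with $Y_\la Y_\kappa=q^{-(\la,\kappa)}Y_{\la+\kappa}$. It is an algebra over $R=\Z[v^{\pm1},\zeta^{\pm1}]$, where $\zeta=Y_z$. For an $R$-algebra $K$ which is a commutative domain, set $\Tc_K=\Tc\otimes_RK$. For $d\ge0$ put
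$$
P_d(y)=\prod_{p=1}^d(1+q^{d+1-2p}y),\qquad P_{-d}=P_d^{-1}.
$$
Given a vector $e$ of a seed, the \emph{mutation} $\mu_e^\pm$ changes the seed and acts on the skew field of $\Tc_K$ by
\beq\label{eq:mut}
e\mapsto-e,\qquad e'\mapsto e'+\max\{\pm(e,e'),0\}\,e,\qquad Y_\la\mapsto Y_\la\,P_{-d}(q^{\pm d}Y_{\pm e}),
\eeq
where $e'$ runs over the other vectors of the seed and $d=(\la,e)$. The convention of~\cite{ACD24} is $\mu^-$. The two signs give the same chart up to a monomial change of variables. The \emph{universally Laurent algebra} $\Lbb_K$ consists of the elements which stay in $\Tc_K$ under all sequences of mutations. We write $\Lbb=\Lbb_R$. Specialization maps $\Lbb$ to $\Lbb_K$.

A \emph{cluster automorphism} of $\Lbb$ is a sequence of mutations followed by an isometry taking the resulting seed to the initial one. Such an isometry preserves $\tLa$. It also fixes $z$, because $z$ has positive coordinates in every seed. Indeed, a mutation changes only one coordinate of $z$, and the kernel is spanned by a positive vector for both quivers in the mutation class, namely $X_7$ and its mutation at $c$, see~\cite{DO08}.

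\subsection{Theta functions}
Let $\La^+$ be the monoid generated by the initial seed. We add principal coefficients by passing to the lattice $\tLa\oplus\La^*$, in which $\La^*$ is isotropic and $(\la,w)=w(\la)$ for $\la\in\tLa$, $w\in\La^*$. For $\la$ in this lattice, put $\theta_\la=(\,\cdot\,,\la)\in\La^*$. The scattering diagram in $\La^*_\R$ defines a theta function $\vt_\la$ with \emph{label} $\la$. Half-integral labels differ from the usual ones only by square roots of frozen variables.

We use the following facts from~\cite[Theorems 1.1, 1.2 and Section 1.2]{DM21}, which quantize results of~\cite{GHKK18}.

\begin{enumerate}
\item[(T1)] We have $\vt_\la=\sum_{\nu\in\La^+}c_\nu Y_{\la+\nu}$, where $c_0=1$ and the $c_\nu$ are positive and invariant under $v\mapsto v^{-1}$. At $v=1$ this is the theta function of~\cite{GHKK18}. Moreover, $\vt_0=1$, and $\vt_{\la+z}=\zeta\vt_\la$ for $\la\in\tLa$.
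\item[(T2)] The product $\vt_\la\vt_\kappa$ is a combination of the $\vt_{\la+\kappa+\nu}$, $\nu\in\La^+$, with positive coefficients, and $\vt_{\la+\kappa}$ occurs in it.
\item[(T3)] Call $\vt_\la$ \emph{finite} if it is a Laurent polynomial. The finite theta functions with labels in $\tLa$ lie in $\Lbb$ and have positive coefficients in every cluster chart. A cluster automorphism permutes them. It acts on the points $\theta_\la$ by a piecewise linear homeomorphism of $\La^*_\R$ which permutes the cluster chambers.
\item[(T4)] Each generic point $Q\in\La^*_\R$ defines an algebra homomorphism $\iota_Q$ to the completed quantum torus. If $Q$ lies in a cluster chamber, then $\iota_Q$ is the expansion in the corresponding chart, up to a monomial change of variables, and $\iota_Q(\vt_\la)=Y_\la$ for all $\theta_\la$ in that chamber. For a seed reached by mutations $\mu_e^+$ with $e\in\La^+$, the chamber is the cone dual to the seed, and $\iota_Q$ is the composite of these mutations.
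\end{enumerate}
We need one more standard property, see the proof of~\cite[Proposition 6.4]{GHKK18}.
\begin{enumerate}
\item[(T5)] If $f$ is a finite combination of theta functions, then the coefficient of $\vt_\kappa$ in $f$ equals the coefficient of $Y_\kappa$ in $\iota_Q(f)$, for all generic $Q$ sufficiently close to $\theta_\kappa$.
\end{enumerate}
It holds because the ray $Q+\R_{\ge0}\theta_\kappa$ then meets no wall of the relevant order, so that a broken line ending at $Q$ with exponent $\kappa$ is straight.

Let $\tr\colon\Tc\to R$ be the $R$-linear constant term, so that $\tr(1)=1$ and $\tr(Y_\la)=0$ for $\la\notin\Z z$. Since $\theta_z=0$, property (T5) applied in the initial chamber gives
\beq\label{eq:tr}
\tr(\vt_\la)=0\qquad\text{for finite }\vt_\la\text{ with }\la\in\tLa\setminus\Z z.
\eeq

\section{The universally Laurent algebra}

In this section we prove that the embedding of~\cite{ACD24} is onto.

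\subsection{Cylinder}
Consider a single petal and drop its index. Let $\Tc^{cyl}_K$ be the quantum torus spanned by the $Y_{ma/2+n\delta}$ with $m,n\in\Z$. Let $\tau$ be the mutation $\mu_b^+$ followed by the isometry $-b\mapsto a$, $a+2b\mapsto b$. Put
$$
L=Y_\delta+Y_{-\delta}+Y_{\delta-a},\qquad H_r=\tau^r(Y_{a/2}).
$$
By~\eqref{eq:mut}, we have $\tau(L)=L$ and
$$
H_{-1}=Y_{a/2-\delta},\qquad H_0=Y_{a/2},\qquad H_1=Y_{\delta+a/2}+Y_{\delta-a/2}.
$$
The following relations hold for all $r,s\in\Z$:
\begin{gather}
H_rL=vH_{r+1}+v^{-1}H_{r-1},\qquad LH_r=v^{-1}H_{r+1}+vH_{r-1},\label{eq:HL}\\
H_{r-1}H_{s+1}-qH_rH_s=v^{r-s}S_{s-r}(L).\label{eq:HH}
\end{gather}
Indeed, by $\tau$-invariance we may take $r=0$. Then~\eqref{eq:HL} and the cases $s=-1,0$ of~\eqref{eq:HH} are direct computations. Both sides of~\eqref{eq:HH} satisfy the recursion $X_sL=vX_{s+1}+v^{-1}X_{s-1}$, which gives the other cases.

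\begin{lemma}\label{lem:cyl}
Suppose that $f\in\Tc^{cyl}_K$ stays Laurent under $\mu_a^+$ and under $\mu_b^+$, and that all its exponents have $m\le0$. Then $f\in K[L]$.
\end{lemma}

\begin{proof}
Let $f\ne0$, and let $N$ and $N'$ be the maxima of $(\la,a)=n$ and of $(\la,b)=-m-n$ on its exponents. If $N>0$, then the sum of the terms with $n=N$ is divisible by $P_N(q^NY_a)$. So it has two exponents whose values of $m$ differ by at least $2N$. One of them has $m\le-2N$, whence $N'\ge N$. In the same way, $N'>0$ implies $N\ge N'$.

If $N,N'\le0$, then $0\le m+n\le n\le0$ for all exponents, and $f$ is constant. Otherwise $N=N'>0$. The terms with $n=N$ then have $-2N\le m\le0$, so $Y_{N\delta}$ is one of them. Subtracting a multiple of $L^N$ removes this monomial, preserves the hypotheses, and does not increase $N$. By what we have just shown, the difference is zero or has smaller $N$. We conclude by induction.
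\end{proof}

\subsection{Closed surface of genus 2}
The torus $\Tc_K$ lies in the tensor product over $K$ of three copies of $\Tc^{cyl}_K$, and mutations in the $i$-th petal act on the $i$-th factor only. We write $L_i$, $H_r^{(i)}$, $\tau_i$ for the corresponding copies of $L$, $H_r$, $\tau$. Each $\tau_i$ is a cluster automorphism. For $j<k$, define
\beq\label{eq:M}
M_i^{r,s}=\zeta\,H^{(j)}_{r-1}H^{(k)}_{s-1}+L_i\,H^{(j)}_rH^{(k)}_s+\zeta^{-1}H^{(j)}_{r+1}H^{(k)}_{s+1},\qquad M_i=M_i^{0,0},
\eeq
so that $M_i^{r,s}=\tau_j^r\tau_k^s(M_i)$. The elements $L_i$ and $M_i$ are the elements $L_{B_{jk}}$ and $L_{A_i}$ of~\cite{ACD24}.

\begin{theorem}[{\cite[Section 4]{ACD24}}]\label{thm:embed}
The elements $L_i$ and $M_i$ lie in $\Lbb$, and there is a cluster automorphism $\sigma$ interchanging $L_i$ and $M_i$ for all $i$. For $\zeta=-q/t$, there is an embedding $\SH\to\Lbb_F$ with $\Oc_{B_i}\mapsto L_i$ and $\Oc_{A_i}\mapsto M_i$. It intertwines the twists along $B_i$ and $A_i$ with $\tau_i$ and $\sigma\tau_i\sigma^{-1}$.
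\end{theorem}

The embedding exists for every $t\in F^\times$. It is obtained by comparing~\eqref{eq:OA} with~\eqref{eq:M} in the tensor cube of the faithful representation $L\mapsto x+x^{-1}$, $H_r\mapsto\sqrt{-1}\,v^{-1}\check H_{r+1}$. To construct $\sigma$, one may apply $\mu^-$ at $c$, at the three vectors $a_i+c$, and at $2c+a_1+a_2+a_3$. This gives a seed of the initial shape, with $a_i'=c+2\delta_i$ and $b_i'=c+2h_i$. The resulting automorphism sends $M_i$ to $L_i$ and $L_i$ to $M_i^{-1,-1}$, and one composes it with $\tau_1\tau_2\tau_3$.

Put $(\omega_{-1},\omega_0,\omega_1)=(\zeta,L_1,\zeta^{-1})$. Applying~\eqref{eq:HH} in the second petal, we get
\beq\label{eq:E}
E^{s,s'}:=M_1^{-1,s}M_1^{1,s'}-qM_1^{0,s}M_1^{0,s'}=\sum_{p,p'=-1}^1v^{p-p'}\omega_p\,\omega_{p'}\,S_{p'-p}(L_2)\,H^{(3)}_{s+p}H^{(3)}_{s'+p'}.
\eeq
Take $s=s'=0$, and use $H_{\mp1}H_{\pm1}=q^{\pm1}H_0^2+1$. The result is
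\beq\label{eq:torus}
\tau_2^{-1}(M_1)\,\tau_2(M_1)=q\,T_2(M_1)+q^{-1}T_2(L_2)+L_C+q+q^{-1},
\eeq
where, with all $H$'s taken in the third petal,
\beq\label{eq:LC}
L_C=\zeta^2H_{-1}^2+\zeta^{-2}H_1^2+(L_1^2+L_2^2-2)H_0^2+v^{-1}L_1L_2\big(\zeta H_{-1}H_0+\zeta^{-1}H_0H_1\big).
\eeq
This expression is symmetric in the indices 1 and 2, so~\eqref{eq:torus} also holds with these indices interchanged. The equality of the two Casimir elements was proved for difference operators in~\cite[Theorem 4.1]{Sar26}.

\subsection{Leading terms}
We grade $\Tc_K$ by the vector $m\in\Z^3$, and order $\Z^3$ first by $|m|$ and then lexicographically. For $g=\sum g_nx^n\in K[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$, write $[g]_m=\sum g_nY_{m\cdot a/2+n\cdot\delta}$. Then
\beq\label{eq:prod}
[g]_m\,[g']_{m'}=\big[g(v^{-m'}x)\,g'(v^mx)\big]_{m+m'},
\eeq
where $v^mx=(v^{m_1}x_1,v^{m_2}x_2,v^{m_3}x_3)$. The \emph{leading term} of a nonzero element is its component of highest degree.

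For $\eps\in\{\pm1\}^3$, the vector $z-\eps\cdot\delta$ has degree zero, and $(\la,z-\eps\cdot\delta)=\eps\cdot m/2$. Among these eight vectors are $c$, $c_i=c+2\delta_i$ and $c_{12}=c+2\delta_1+2\delta_2$. For $m\in\Z^3_{\ge0}$ with $|m|$ even, put
$$
D_m=\prod_{\eps\,:\;\eps\cdot m>0}P_{\eps\cdot m/2}(\zeta x^{-\eps}).
$$
We call $g$ \emph{$m$-symmetric} if it is invariant under $x_i\mapsto x_i^{-1}$ for each $i$ with $m_i=0$. For example, $D_m$ is $m$-symmetric.

\begin{lemma}\label{lem:lead}
Suppose that $f\in\Tc_K$ has leading term $[g]_m$ and that $f'=\mu_e^\pm(f)$ lies in $\Tc_K$.
\begin{enumerate}
\item If $\pm e$ has negative degree, then $f'$ has leading term $[g]_m$.
\item If the sign is $+$ and $e=z-\eps\cdot\delta$ with $\eps\cdot m\ge0$, then $f'$ has leading term $[g']_m$, where $g=g'P_{\eps\cdot m/2}(\zeta x^{-\eps})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, clear the denominators in~\eqref{eq:mut}. All the factors involved are polynomials in $Y_{\pm e}$ with constant term 1, so they do not change leading terms. In the second case the mutation preserves degrees, and it remains to note that $Y_\la(q^dY_e)^p=Y_{\la+pe}$ for $d=(\la,e)$.
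\end{proof}

\begin{prop}\label{prop:upper}
The leading term of a nonzero $f\in\Lbb_K$ has the form $[gD_m]_m$, where $m\in\Z^3_{\ge0}$ and $g$ is an $m$-symmetric Laurent polynomial.
\end{prop}

\begin{proof}
Let $[g_0]_m$ be the leading term. Expand $f$ in the monomials of the petals $j,k$, and consider the monomials of degrees $m_j,m_k$. Their coefficients lie in the $i$-th copy of $\Tc_K^{cyl}$, have degree at most $m_i$, and stay Laurent under the mutations at $a_i$ and $b_i$. If $m_i\le0$, they are polynomials in $L_i$ by Lemma~\ref{lem:cyl}. Since $L_i$ has leading term $[x_i+x_i^{-1}]_0$, we conclude that $m\in\Z_{\ge0}^3$ and that $g_0$ is $m$-symmetric. It remains to prove that $D_m$ divides $g_0$.

Suppose first that $m$ satisfies the triangle inequalities. Apply $\mu_c^+$, which replaces each $b_i$ by $b_i+c$. Next apply $\mu^+$ at these three mutually orthogonal vectors, which replaces each $a_i$ by $c_i$. Finally, apply $\mu^+$ at the mutually orthogonal vectors $c_1,c_2,c_3$. The vectors $b_i+c$ have negative degree. The vectors $c,c_1,c_2,c_3$ correspond to four sign vectors with $\eps\cdot m\ge0$, and the other four sign vectors are their negatives. By Lemma~\ref{lem:lead}, the leading term of the result is $[g_0/D_m]_m$.

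Otherwise we may assume by symmetry that $m_3>m_1+m_2$. Apply the mutations below, where each row lists five vectors of the current seed:
$$
\begin{array}{c|ccccc}
&a_1&b_1&a_2&b_2&c\\ \hline
\mu^+_c&a_1&b_1+c&a_2&b_2+c&-c\\
\mu^+_{b_1+c},\ \mu^+_{b_2+c}&c_1&-b_1-c&c_2&-b_2-c&b_1+b_2+c\\
\mu^+_{c_1},\ \mu^+_{c_2}&-c_1&a_1&-c_2&a_2&b_1+b_2+c\\
\mu^-_{a_1},\ \mu^-_{a_2}&a_2-c_1&-a_1&a_1-c_2&-a_2&c_{12}
\end{array}
$$
Then apply $\mu^+_{c_{12}}$. The vectors $b_i+c$ and $-a_i$ have negative degree. The vectors $c,c_1,c_2,c_{12}$ correspond to the four sign vectors with $\eps_3=1$, which are those with $\eps\cdot m>0$. So the leading term of the result is again $[g_0/D_m]_m$.

In both cases the result lies in $\Tc_K$, and therefore $g_0/D_m$ is a Laurent polynomial.
\end{proof}

Let $\mathbb A\subseteq\Lbb$ be the $R$-subalgebra generated by the fifteen elements
\beq\label{eq:gens}
L_i,\qquad M_i^{r,s},\qquad i\in\{1,2,3\},\quad r,s\in\{0,1\}.
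\eeq
By~\eqref{eq:HL}, it contains $M_i^{r,s}$ for all $r,s\in\Z$, and hence all $E^{s,s'}$.

\begin{prop}\label{prop:lower}
Let $m\in\Z^3_{\ge0}$ with $|m|$ even, and let
\beq\label{eq:g}
g=\prod_{m_i>0}x_i^{n_i}\prod_{m_i=0}(x_i+x_i^{-1})^{n_i},
\eeq
where $n_i\in\Z$ in the first product and $n_i\ge0$ in the second. Then some element $G_{m,n}\in\mathbb A$ has leading term $[gD_m]_m$.
\end{prop}

\begin{proof}
Put $\ell_i=x_i+x_i^{-1}$. By~\eqref{eq:HL}, the leading term of $H_r$ is $[x^r]_1$. So $M_1^{r,s}$ has degree $(0,1,1)$ and leading coefficient
$$
x_2^rx_3^s\Big(\frac{\zeta}{x_2x_3}+\ell_1+\frac{x_2x_3}{\zeta}\Big)=\zeta^{-1}x_2^{r+1}x_3^{s+1}D_{(0,1,1)}.
$$
Put $y=\zeta/x_3$. By~\eqref{eq:E} and~\eqref{eq:prod}, the element $E^{s,s'}$ has degree $(0,0,2)$ and leading coefficient
$$
v^{s'-s}x_3^{s+s'}\big(y^2+y^{-2}+\ell_1\ell_2(y+y^{-1})+\ell_1^2+\ell_2^2-2\big)=v^{s'-s}x_3^{s+s'}y^{-2}D_{(0,0,2)}.
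$$
The same holds after permuting the indices.

If $m$ satisfies the triangle inequalities, it is a sum of copies of $(0,1,1)$, $(1,0,1)$ and $(1,1,0)$. If, say, $m_3>m_1+m_2$, it is a sum of copies of $(0,1,1)$, $(1,0,1)$ and $(0,0,2)$. In either case no form $\eps\cdot m$ takes both signs on the summands. For two degrees $m',m''$ with this property we have
$$
[D_{m'}]_{m'}[D_{m''}]_{m''}=[D_{m'+m''}]_{m'+m''},
$$
by~\eqref{eq:prod} and the identity $P_d(q^{d'}y)P_{d'}(q^{-d}y)=P_{d+d'}(y)$. Hence products of the above elements realize, up to units of $R$, any monomial in the variables $x_i$ with $m_i>0$. Multiplication by powers of the $L_i$ with $m_i=0$ supplies the remaining factors.
\end{proof}

\begin{theorem}\label{thm:iso}
\leavevmode
\begin{enumerate}
\item The algebra $\Lbb$ is a free $R$-module, and it is generated over $R$ by the fifteen elements~\eqref{eq:gens}. For every domain $K$ over $R$, the map $\Lbb\otimes_RK\to\Lbb_K$ is an isomorphism.
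\item For every field $F\supseteq\C(v)$ and every $t\in F^\times$, the embedding of Theorem~\ref{thm:embed} is a $\Gamma_{2,0}$-equivariant isomorphism $\SH\simeq\Lbb_F$.
\end{enumerate}
\end{theorem}

\begin{proof}
The products~\eqref{eq:g} form a $K$-basis of the $m$-symmetric Laurent polynomials. So the images of the $G_{m,n}$ in $\Lbb_K$ have linearly independent leading terms. By Proposition~\ref{prop:upper}, the degree of any nonzero $f\in\Lbb_K$ can be lowered by subtracting a combination of them. This process terminates, because $\Z^3_{\ge0}$ is well ordered. Thus the $G_{m,n}$ form a basis of $\Lbb_K$ for every $K$, including $K=R$. This proves (1). For (2), the relations~\eqref{eq:HL} give
\beq\label{eq:twist}
\tau_j(M_i^{r,s})=\frac{vM_i^{r,s}L_j-v^{-1}L_jM_i^{r,s}}{q-q^{-1}},\qquad j\ne i.
\eeq
Hence all fifteen generators lie in the image of $\SH$.
\end{proof}

In particular, taking $t$ to be an indeterminate, we see that $\Gamma_{2,0}$ acts on $\Lbb$ by cluster automorphisms.

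\begin{prop}\label{prop:skein}
There is a $\Gamma_{2,0}$-equivariant isomorphism $\Lbb/(\zeta-1)\simeq\Sk$ which sends $L_i$, $M_i$, $L_C$ to $B_i$, $A_i$, $C$.
\end{prop}

\begin{proof}
The value $\zeta=1$ corresponds to $t=-q$. So Theorems~\ref{thm:CS} and~\ref{thm:iso} give an isomorphism over $\C(v)$ with $L_i\mapsto B_i$ and $M_i\mapsto A_i$. By~\eqref{eq:sk1}, we have $\tau_\beta(\alpha)=(v\alpha\beta-v^{-1}\beta\alpha)/(q-q^{-1})$ for curves which meet once. Comparison with~\eqref{eq:twist} and its image under $\sigma$ shows that the isomorphism is equivariant.

Both $\Lbb/(\zeta-1)$ and $\Sk$ are free over $\Z[v^{\pm1}]$, so they embed in their extensions to $\C(v)$. By equivariance, the generators~\eqref{eq:gens} are sent to curves, and every non-separating curve comes from $\Lbb/(\zeta-1)$. By~\eqref{eq:sk2}, the non-separating curves generate $\Sk$. So the two integral forms correspond. Finally, $L_C\mapsto C$ by~\eqref{eq:sk2} and~\eqref{eq:torus}.
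\end{proof}

\section{The canonical basis}

In this section we show that the theta functions form a basis of $\Lbb$, and then compute them.

\subsection{Theta basis}
We begin with the loop in a petal. A more general result on loops in Kronecker subquivers appears in~\cite{CMMM25}; we give a direct proof of the case we need.

\begin{lemma}\label{lem:loop}
We have $\vt_{-\delta_i}=L_i$.
\end{lemma}

\begin{proof}
Drop the index $i$, and let $w\in\La^*$ be the vector of the dual basis corresponding to $b$. Apply $\mu^+$ at $b,\ b+2\delta,\ \dots,\ b+2(N-1)\delta$. The petal becomes $\{a-2N\delta,\,b+2N\delta\}$, and the chamber of the new seed contains $\theta_{w-N\delta}$. These mutations fix $Y_{w-a/2}$ and send $H_{-N}$ to $Y_{a/2-N\delta}$. Hence $\vt_{w-N\delta}=Y_{w-a/2}H_{-N}$ by (T4). By~\eqref{eq:HL}, its exponents lie within a bounded distance of $N\nabla$, where $\nabla$ is the triangle with vertices $-\delta$, $\delta$, $\delta-a$.

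We claim that all exponents of $\vt_{-\delta}$ lie in $\nabla$. By (T1) we may set $v=1$. The wall functions then have constant term 1 and non-negative coefficients~\cite[Theorem 1.13]{GHKK18}. So the exponents of $\vt_{\la_0}$ are the final exponents $\la_r$ of broken lines ending at a generic point $Q_{r+1}$ of the initial chamber. Such a line is given by exponents $\la_p=\la_{p-1}+\nu_p$ and bending points
$$
Q_p\in Q_{p+1}+\R_{>0}\,\theta_{\la_p},\qquad 1\le p\le r.
$$
The point $Q_p$ is interior to walls in $\nu_p^\perp$, and $Y_{\nu_p}$ occurs in $f_p^{|(\bar\nu_p,\la_{p-1})|}$. Here $f_p$ is the product of the functions on these walls, $\bar\nu_p$ is the primitive vector proportional to $\nu_p$, and $(\bar\nu_p,\la_{p-1})\ne0$.

Take a broken line with $\la_0=-\delta$. For small $\eta>0$ and $N$ large compared with $\eta$, put
$$
N_p=\big\lfloor(1-\eta^{r+1-p})N\big\rfloor,\qquad\la_0'=w-N\delta,\qquad\la'_p=\la'_{p-1}+N_p\nu_p.
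$$
Then $\la'_{p-1}=N\la_{p-1}+O(\eta^{r+2-p}N+1)$, so that $|(\bar\nu_p,\la'_{p-1})|\ge N_p|(\bar\nu_p,\la_{p-1})|$. Hence $Y_{N_p\nu_p}$ occurs in $f_p^{|(\bar\nu_p,\la'_{p-1})|}$. The vectors $\theta_{\la'_p}/N$ are close to the $\theta_{\la_p}$, which are transverse to the walls. Tracing back from a generic point near $Q_{r+1}$, we thus obtain a broken line with exponents $\la'_p$ which bends at the same walls. Therefore $\la'_r$ is an exponent of $\vt_{w-N\delta}$. Letting $N\to\infty$ and then $\eta\to0$, we get $\la_r\in\nabla$, as claimed.

The only points of $-\delta+\La$ in $\nabla$ are its vertices. So $\vt_{-\delta}$ is finite, and it is a polynomial in $L$ by (T3) and Lemma~\ref{lem:cyl}. Its exponents force it to be a multiple of $L$, and the multiple is 1 by (T1).
\end{proof}

From now on, all labels lie in $\tLa$ unless stated otherwise.

\begin{prop}\label{prop:theta}
All theta functions $\vt_\la$, $\la\in\tLa$, are finite, and they form a $\Z[v^{\pm1}]$-basis of $\Lbb$.
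\end{prop}

\begin{proof}
By (T1) and (T2), there is no cancellation in the expansion of a product of two finite theta functions. So it is a finite combination of finite theta functions. Thus the finite theta functions, which are linearly independent by (T1), span an $R$-subalgebra of $\Lbb$. Their labels form a monoid $\Theta$. By Lemma~\ref{lem:loop} and (T3), the elements $L_i$ and $M_i^{r,s}$ are finite theta functions. So the subalgebra is all of $\Lbb$, by Theorem~\ref{thm:iso}.

The label of a theta function is its least exponent in the order defined by $\La^+$. For $M_i^{r,s}$ it comes from the last summand of~\eqref{eq:M}. We find that $\Theta$ contains
$$
\pm z,\qquad-\delta_i,\qquad h_i-z,\qquad\delta_j+\delta_k-h_i-z,
$$
the last two being the labels of $M_i^{-1,-1}$ and $M_i$. These vectors generate $\tLa$ as a monoid.
\end{proof}

It follows from~\eqref{eq:tr} that $\tr$ is invariant under cluster automorphisms. It also follows that the images of the theta functions form a basis of $\Sk$, which is permuted by $\Gamma_{2,0}$. Two theta functions have the same image if and only if they differ by a power of $\zeta$.

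\subsection{Bracelets}
Call an element of $\Lbb$ \emph{$\vt$-positive} if all its coefficients in the theta basis are positive. Fix a standard pants decomposition $\Pi$, and let $(u_1,u_2,u_3)$ be $(L_1,L_2,L_3)$ or $(L_1,L_2,L_C)$ accordingly. These three elements commute. Their least exponents $(\la_1,\la_2,\la_3)$ are
$$
(-\delta_1,-\delta_2,-\delta_3)\qquad\text{or}\qquad(-\delta_1,-\delta_2,\rho),\qquad\text{where }\rho=b_3-2z.
$$
For $\mathbf k\in\Z^3_{\ge0}$, put $u_{\mathbf k}=\prod_{k_i>0}T_{k_i}(u_i)$. The images of the $u_{\mathbf k}$ in $\Sk$ are the bracelets supported on $\Pi$.

The three forms $(\,\cdot\,,\la_i)$ are non-positive on all exponents of $u_1,u_2,u_3$. For $L_C$ this is seen from~\eqref{eq:LC}. Consider the subalgebra of $\Tc$ spanned by the monomials with this property. The map $\pi$ which keeps only the monomials on which all three forms vanish is a homomorphism on this subalgebra. By inspection $\pi(u_i)=Y_{\la_i}+Y_{-\la_i}$, so that
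\beq\label{eq:pi}
\pi(u_{\mathbf k})=\prod_{k_i>0}\big(Y_{k_i\la_i}+Y_{-k_i\la_i}\big).
\eeq
In particular, $\tr(u_i)=0$ and $\tr(u_i^2)=2$. Moreover, the coefficient of $u_{\mathbf k}$ in a polynomial in $u_1,u_2,u_3$ is its Laurent coefficient at the exponent $\sum k_i\la_i$. The same is true at $\zeta=1$, since the $\la_i$ are independent modulo $z$.

\begin{lemma}\label{lem:key}
If $u_{\mathbf k}$ is $\vt$-positive, then it is a theta function.
\end{lemma}

\begin{proof}
Denote images in $\Sk$ by a bar. Write $\bar u_{\mathbf k}=\sum_pd_p\bar\vt_p$, with distinct $\bar\vt_p$ and nonzero positive $d_p$. The Dehn twists along the curves of $\Pi$ fix $\bar u_{\mathbf k}$, so they permute the finitely many $\bar\vt_p$. A multicurve which intersects a curve $\gamma$ has an infinite orbit under $\tau_\gamma$. Hence each $\bar\vt_p$ is a combination of multicurves disjoint from $\Pi$, and so of the bracelets $\bar u_{\mathbf k'}$. The coefficients of this combination are Laurent coefficients of $\bar\vt_p$, and are therefore positive.

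As there is no cancellation, each $\bar\vt_p$ is a multiple of $\bar u_{\mathbf k}$. So there is only one summand, and its coefficient is a power of $v$. By $\vt$-positivity, $u_{\mathbf k}$ itself is a power of $v$ times a single theta function. That power is trivial by (T1), since $u_{\mathbf k}$ has a Laurent coefficient equal to 1.
\end{proof}

\begin{lemma}\label{lem:cheb}
If $u=u_i$ is a theta function, then so is $T_d(u)$ for every $d\ge1$.
\end{lemma}

\begin{proof}
Write $T_d=T_d(u)$ and $\la=\la_i$, so that $u=\vt_\la$. We use induction on $d$. By Lemma~\ref{lem:key}, it suffices to show that $T_d$ is $\vt$-positive.

The element $u^2$ is $\vt$-positive, and by~\eqref{eq:tr} the coefficient of $\vt_0$ in it is 2. Hence $T_2=u^2-2$ is $\vt$-positive.

Let $d_0$ be the coefficient of $u$ in the $\vt$-positive element $uT_2=T_3+u$. By~\eqref{eq:pi}, the monomial $Y_\la$ has coefficient 1 in $uT_2$. Since all theta functions have positive Laurent coefficients, $d_0$ is 0 or 1. Now set $v=1$. In the cube of a commutative series with integer coefficients, the coefficient of $Y_\la$ is divisible by 3, because $\la\notin3\tLa$. By (T5), the coefficient of $u$ in $u^3=uT_2+2u$ is therefore divisible by 3. (This is a case of the Frobenius congruence of~\cite{Man21}.) Thus $d_0=1$, and $T_3$ is $\vt$-positive.

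For $d\ge4$ we have
$$
T_d=uT_{d-1}-T_{d-2}=T_2T_{d-2}-T_{d-4}.
$$
By the first expression, only the coefficient of $T_{d-2}$ in $T_d$ can fail to be positive. By the second, that coefficient is positive too.
\end{proof}

\begin{lemma}\label{lem:sep}
The element $L_C$ is a theta function.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:loop} and~\ref{lem:cheb} and the automorphism $\sigma$, the elements $T_2(L_i)$ and $T_2(M_i)$ are theta functions. They are distinct, as their images in $\Sk$ are. The left side of~\eqref{eq:torus} is $\vt$-positive. So all coefficients of $L_C$ are positive, except possibly those of $T_2(M_1)$, $T_2(L_2)$ and 1. After interchanging the indices 1 and 2, the only possible exceptions are $T_2(M_2)$, $T_2(L_1)$ and 1. The coefficient of 1 vanishes, because $\tr(L_C)=0$. Hence $L_C$ is $\vt$-positive, and Lemma~\ref{lem:key} applies.
\end{proof}

\begin{theorem}\label{thm:basis}
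For each curve $\gamma$ there is a unique theta function $L_\gamma$ which has image $\gamma$ in $\Sk$ and satisfies $\tr(L_\gamma^2)=2$. We have $L_{B_i}=L_i$, $L_{A_i}=M_i$, and $\phi(L_\gamma)=L_{\phi(\gamma)}$ for $\phi\in\Gamma_{2,0}$. The elements attached to disjoint curves commute. The theta functions are precisely the products
\beq\label{eq:bracelet}
\zeta^n\,T_{k_1}(L_{\gamma_1})\cdots T_{k_r}(L_{\gamma_r}),
\eeq
where $n\in\Z$ and $T_{k_1}(\gamma_1)\cdots T_{k_r}(\gamma_r)$ is a bracelet. In particular, these products form a $\Z[v^{\pm1}]$-basis of $\Lbb$ with positive structure constants. Those with $n=0$ form a basis of $\SH$.
\end{theorem}

\begin{proof}
The elements $L_i$, $M_i$ and $L_C$ have the two required properties, and their images under $\Gamma_{2,0}$ give $L_\gamma$ for all curves. Two theta functions with the same image differ by some $\zeta^n$, and the condition on $\tr$ forces $n=0$. Uniqueness implies equivariance.

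By Lemmas~\ref{lem:loop}, \ref{lem:cheb} and~\ref{lem:sep}, each $u_{\mathbf k}$ is a product of theta functions. It is thus $\vt$-positive, and so it is a theta function by Lemma~\ref{lem:key}. A mapping class takes any family of disjoint curves into a standard pants decomposition. Hence the elements $L_\gamma$ attached to such a family commute, and every product~\eqref{eq:bracelet} is a theta function.

The bracelets are therefore contained in the basis of $\Sk$ formed by the images of the theta functions. Being a basis themselves, they exhaust it. So every theta function has the form~\eqref{eq:bracelet}, in a unique way. The remaining statements follow from (T2), Proposition~\ref{prop:theta} and Theorem~\ref{thm:iso}.
\end{proof}

Setting $\zeta=1$, we obtain Thurston's conjecture in genus 2.

\begin{cor}\label{cor:thurston}
The structure constants of the skein algebra of $\Sigma_{2,0}$ in the bracelets basis lie in $\Z_{\ge0}[v^{\pm1}]$.
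\end{cor}

\subsection{Positivity in cluster charts}
For general quivers, positivity in all cluster charts is weaker than $\vt$-positivity, see~\cite[Section 1.2]{DM21}. For $X_7$ the two notions agree.

\begin{theorem}\label{thm:atomic}
An element of $\Lbb$ has positive coefficients in every cluster chart if and only if it is a combination of the products~\eqref{eq:bracelet} with positive coefficients.
\end{theorem}

\begin{proof}
One implication is contained in (T3). Let $\Delta$ be the closure of the union of the cluster chambers. By (T4) and (T5), the converse follows once we show that $\theta_\la\in\Delta$ for all $\la\in\tLa$. By (T3), this property of $\vt_\la$ is $\Gamma_{2,0}$-invariant, so it suffices to consider the elements $u_{\mathbf k}$. The label of $u_{\mathbf k}$ is $\sum k_i\la_i$. Indeed, the theta function with this label occurs in $\prod u_i^{k_i}$ by (T2). So it is some $u_{\mathbf k'}$ with all $k_i'\le k_i$, and $\mathbf k'=\mathbf k$ by induction.

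Let $\Pi=\{B_1,B_2,B_3\}$. Perform the mutations from the proof of Lemma~\ref{lem:loop} in all three petals. They produce a cluster chamber containing $\theta_\kappa$ for $\kappa=\sum_i(w_i-Nk_i\delta_i)$. Dividing by $N$ and letting $N\to\infty$, we get $\theta_\la\in\Delta$. Thus the property holds for all theta functions supported on a pants decomposition with three non-separating curves.

Now let $\Pi=\{B_1,B_2,C\}$. Call a curve \emph{transverse} if it is non-separating, is disjoint from $B_1$ and $B_2$, and meets $C$ twice. For such a curve $\beta$, resolve the two crossings in the four-holed sphere $\Sigma_{2,0}\setminus(B_1\cup B_2)$. This gives
$$
C\beta=q\beta'+q^{-1}\beta''+2B_1B_2
$$
in $\Sk$, where $\beta'$ and $\beta''$ are again transverse.

We claim that for every $N\ge0$ the image of $\vt_{N\rho-\delta_3}$ in $\Sk$ is a transverse curve $\beta_N$. For $N=0$ it is $B_3$. By (T2), the next theta function occurs in $L_C\,\vt_{N\rho-\delta_3}$. Its image is not $B_1B_2$, since its label is not congruent to $-\delta_1-\delta_2$ modulo $z$. This proves the claim.

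Consequently, the theta function with label $N(k_1\la_1+k_2\la_2)+k_3(N\rho-\delta_3)$ occurs in a monomial in $L_1$, $L_2$ and $\vt_{N\rho-\delta_3}$. So it is supported on the three non-separating curves $B_1,B_2,\beta_N$, and its label gives a point of $\Delta$. Dividing by $N$ and passing to the limit finishes the proof.
\end{proof}

The exponents of $\vt_\la$ lie in $\la+\La$. Hence the $\vt_\la$ with $\la\in\La$ form a basis of the universally Laurent algebra of $X_7$ itself, without the cover. The lattice $\La$ is the set of integral tropical points of the dual cluster variety. By Theorem~\ref{thm:atomic}, the $\vt_\la$ are the indecomposable universally positive elements, up to powers of $v$. This is the canonical basis predicted in~\cite{FG09}.

\subsection{Cluster automorphisms}
The cluster modular group of $X_7$ was studied by generators and relations in~\cite{Ish20}. Its action on $\Lbb$ can now be described topologically.

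\begin{theorem}\label{thm:group}
The group of cluster automorphisms of $\Lbb$ is the quotient of $\Gamma_{2,0}$ by the hyperelliptic involution.
\end{theorem}

\begin{proof}
A cluster automorphism $\phi$ permutes the products~\eqref{eq:bracelet} and preserves $\tr$. By~\eqref{eq:pi}, the square of such a product has constant term $2^r\zeta^{2n}$. So $\phi$ permutes the elements $T_d(L_\gamma)$. It also permutes the $L_\gamma$, since these are the members of this set which are not Chebyshev polynomials of degree at least 2 in another member. The span of the theta functions with labels in $\La$ is preserved by $\phi$, and it contains $L_C$ but not $L_3$. Hence $\phi$ permutes the non-separating curves.

Suppose that $L_\gamma$ commutes with $L_3$. By~\eqref{eq:prod}, the largest value of $m_3$ on its exponents is zero. Then Lemma~\ref{lem:cyl} shows that $\tau_3$ fixes $L_\gamma$, so $\gamma$ is disjoint from $B_3$. Thus two non-separating curves are disjoint if and only if their elements commute, and $\phi$ preserves disjointness.

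Every automorphism of the disjointness graph of non-separating curves on $\Sigma_{2,0}$ is induced by a homeomorphism~\cite{Irm06}. In our case the homeomorphism preserves orientation, because $\phi$ respects~\eqref{eq:sk1}. So $\phi$ agrees with a mapping class on the generators~\eqref{eq:gens}. Finally, a mapping class acts trivially on $\Lbb$ if and only if it fixes all curves. In genus 2 this happens exactly for the identity and the hyperelliptic involution~\cite[Section 3.4]{FM12}.
\end{proof}

\section{Semi-classical limit}

We conclude with the case $v=1$. By Theorem~\ref{thm:iso}, the ring of regular functions on the covering cluster Poisson variety of type $X_7$ is $\Lbb/(v-1)$. It is therefore generated over $\Z[\zeta^{\pm1}]$ by the fifteen functions~\eqref{eq:gens}, and the classical theta functions~\eqref{eq:bracelet} form its basis. The Teichm\"uller space of $\Sigma_{2,0}$ was described in~\cite{ChS23} by the positive points of the level set $\zeta=1$ of the Casimir function. Theorem~\ref{thm:iso} with $K=\C$ and $v=\zeta=1$, together with Proposition~\ref{prop:skein}, shows that the ring of regular functions on this level set is the complex skein algebra at $v=1$. In other words, every regular function on it is a polynomial in the trace functions of curves.

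\end{document}
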